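\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\title{\bf The Asymptotic Value of the Lov\'asz Number and its Variants on Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\newcommand\eps{\varepsilon}
\newcommand\Erw{\mathrm{E}}
\newcommand\pr{\mathrm{P}}
\newcommand\Var{\mathrm{Var}}
\newcommand\tr{\operatorname{tr}}
\newcommand\He{\mathrm{He}}
\newcommand\gnp{G_{n,p}}
\newcommand\thet{\vartheta}
\newcommand\bthet{\bar\vartheta}
\newcommand\RR{\mathbf{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\scal[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading term of the Lov\'asz number $\thet$, of Schrijver's variant $\thet_{1/2}$, and of Szegedy's variant $\thet_2$ on the random graph $\gnp$, for all $p$ with $np(1-p)\to\infty$.
Coja-Oghlan had found these quantities up to constant factors, and Potechin and Xu recently obtained the constant for $\thet$ at $p=1/2$.
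Our constants are given in terms of the semicircle law and the normal law.
They are pairwise different for each fixed $p$.
For $p\to0$ all three relaxations are $(2+o(1))\sqrt{n/p}$, and the corresponding relaxations of the chromatic number are $(\frac12+o(1))\sqrt{np}$.
For fixed $p$ we also prove that a relative error of $\eps$ has probability $\exp(-\Theta(n))$.\\
\emph{Topics and key words: Lov\'asz number, vector chromatic number, random graphs, semidefinite programming, graph matrices}
\end{abstract}

\section{Introduction and Results}

The Lov\'asz number $\thet(G)$ of a graph $G$ is the value of a semidefinite program. It lies between the independence number $\alpha(G)$ and the chromatic number $\chi(\bar G)$ of the complement \cite{Lovasz}.
Schrijver \cite{Schrijver} and Szegedy \cite{Szegedy} changed the sign constraints of this program so as to move its value towards either end.
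In the notation of \cite{CO}, and with $\thet_1=\thet$,
$$\alpha(G)\leq\thet_{1/2}(G)\leq\thet_1(G)\leq\thet_2(G)\leq\chi(\bar G).$$
The numbers $\bthet_i(G)=\thet_i(\bar G)$ are relaxations of $\chi(G)$, and $\bthet_{1/2}$ is the vector chromatic number of \cite{KMS}.

We are interested in these numbers on the random graph $\gnp$, in which each pair of vertices of $V=\{1,\ldots,n\}$ is an edge with probability $p=p(n)$, independently of all others.
An event occurs \emph{with high probability} (whp.) if its probability tends to $1$ as $n\to\infty$.

Extending work of Juh\'asz \cite{Juhasz}, Coja-Oghlan \cite[Thm.~4]{CO} proved that whp.\ $\thet_i(\gnp)=\Theta(\sqrt{n/p})$ and $\bthet_i(\gnp)=\Theta(\sqrt{np})$ for $c_0/n\leq p\leq1/2$ and $i\in\{1/2,1,2\}$.
Since then the implied constants have been found at the two ends of this range.
For fixed large $d$, Banks and Trevisan \cite{BT} showed that $\bthet_{1/2}(G_{n,d/n})=\frac12\sqrt d+O(1)$ whp.; see \cite{BKM} for random regular graphs.
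At the other end, Potechin and Xu \cite{PX} proved that $\thet(G_{n,1/2})=(1+o(1))\sqrt n$ whp., which settled a long-standing problem (cf.\ \cite{FG}).
We are not aware of an earlier determination of the constant for any other fixed $p$, or for $\thet_{1/2}$ or $\thet_2$ at any fixed $p$.
In this paper we find the constants of all three relaxations on the whole range.

\subsubsection{The probable value of $\thet_i(\gnp)$.}
Let $S$ have the semicircle density $\sqrt{4-x^2}/(2\pi)$ on $[-2,2]$.
For $0<\rho<1$, let $\tau(\rho)\in(-2,2)$ be the unique solution of $\Erw[S(S-\tau)_+]=\rho$, and put $m(\rho)=\Erw(S-\tau(\rho))_+$.
Explicitly, if $\tau=2\cos\theta$ with $0<\theta<\pi$, then
$$\rho=\frac1\pi\Big(\theta-\frac23\sin2\theta+\frac1{12}\sin4\theta\Big),\qquad
m(\rho)=\frac2\pi\Big(\sin\theta-\theta\cos\theta-\frac13\sin^3\theta\Big).$$
For the Lov\'asz number, our result says that if $np(1-p)\to\infty$, then whp.
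\begin{equation}\label{eqLovasz}
\thet(\gnp)=(1+o(1))\sqrt{\frac{m(1-p)}{m(p)}\cdot n}.
\end{equation}

The general statement involves one more parameter $t>0$.
Let $g$ be standard normal, and let $b\in\{0,1\}$ be independent of $g$ with mean $p$.
Set
\begin{equation}\label{eqphi}
\phi=\phi(g,b)=\begin{cases}
b(g+t)-(1-b)(-g-t)_+&\text{ if }i=1/2,\\
b(g+t)&\text{ if }i=1,\\
b(g+t)_+&\text{ if }i=2,
\end{cases}
\end{equation}
and let $\rho=\Erw[g\phi]$, $\mu=\Erw\phi$, $\bar\mu=t-\mu$.
Choose $t$ such that
\begin{equation}\label{eqt}
\mu,\bar\mu>0\quad\text{and}\quad\frac1{m(\rho)m(1-\rho)}=\frac1{\rho(1-\rho)}+\frac1{\mu\bar\mu},
\end{equation}
and define
\begin{equation}\label{eqkappa}
\kappa_i(p)=\Big(\frac{m(1-\rho)}{m(\rho)}\cdot\frac{\rho}{1-\rho}\cdot\frac{\bar\mu}{\mu}\Big)^{1/2}.
\end{equation}

\begin{theorem}\label{Thm_Main}
Let $i\in\{1/2,1,2\}$.
For each $0<p<1$ condition (\ref{eqt}) has a solution, and all solutions yield the same number $\kappa_i(p)$.
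For every $\eps>0$ there is $c_0$ such that for $c_0/n\leq p\leq1-c_0/n$ we have whp.
$$(1-\eps)\kappa_i(p)\sqrt n\leq\thet_i(\gnp)\leq(1+\eps)\kappa_i(p)\sqrt n.$$
\end{theorem}

If $i=1$, then $\rho=p$ and $\mu=pt$, which gives (\ref{eqLovasz}).
The complement of $\gnp$ is distributed as $G_{n,1-p}$, so the theorem covers $\bthet_i$ as well.
It also shows that on dense random graphs the sign constraints of Schrijver and Szegedy affect the leading term.

\begin{theorem}\label{Thm_Strict}
For all $0<p<1$ we have $\kappa_{1/2}(p)<\kappa_1(p)<\kappa_2(p)$, and $\kappa_i(p)\kappa_{1/i}(1-p)=1$ for $i\in\{1/2,1,2\}$.
\end{theorem}

For example, $\kappa_1(1/2)=1$, while solving (\ref{eqt}) numerically gives $\kappa_{1/2}(1/2)\approx0.993$ and $\kappa_2(1/2)\approx1.007$.
On sparse graphs the difference disappears.

\begin{theorem}\label{Thm_Sparse}
Suppose that $p\to0$ and $np\to\infty$. Then for $i\in\{1/2,1,2\}$ we have whp.
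$$\thet_i(\gnp)=(2+o(1))\sqrt{n/p}\quad\text{and}\quad\bthet_i(\gnp)=(1/2+o(1))\sqrt{np}.$$
\end{theorem}

\subsubsection{The concentration of $\thet_i(\gnp)$.}
Let $p$ be fixed.
The large deviation bound \cite[Thm.~1]{CO} shows that a deviation of $\eps\sqrt n$ from the median has probability $\exp(-\Omega(\sqrt n))$.
Arora and Bhaskara \cite{AB} proved that $\thet(G_{n,1/2})$ lies in an interval of polylogarithmic length whp.
For deviations of order $\sqrt n$ we obtain the correct order of the exponent.

\begin{theorem}\label{Thm_Tail}
Let $0<p<1$ and $\eps>0$ be fixed, and let $i\in\{1/2,1,2\}$. Then
$$\pr\big(|\thet_i(\gnp)-\kappa_i(p)\sqrt n|>\eps\sqrt n\big)=\exp(-\Theta(n)).$$
\end{theorem}

\subsubsection{Techniques and related work.}
By a product inequality it suffices to prove upper bounds, i.e.\ to construct dual solutions.
The general form of our solution is due to Potechin and Xu \cite{PX}: one applies a non-negative function to an iteratively defined combination of graph matrices \cite{AMP} and adds a small correction.
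The semicircular behavior of such combinations, and the link between Chebyshev polynomials and concatenation of graphs, also come from \cite{PX}.
We do not use their results, but prove the versions that we need.

Three ingredients are added here.
First, to meet inequality constraints we alternate the spectral function with a non-linear \emph{entrywise} function, and we determine the optimal pair of functions for each $p$.
This iteration is a matrix analogue of approximate message passing in the form of \cite{MaPing,VAMP}. We track the overlap of consecutive iterates as in \cite{Bolthausen}, and we describe entrywise functions by Hermite polynomials of diagrams as in \cite{JP}.
Secondly, the iteration is subcritical, so that a crude norm bound suffices for the correction.
Thirdly, an $\ell_1$-bound on all primal solutions allows us to ignore errors that are small entry by entry.

\subsubsection{Organization.}
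Sec.~\ref{Sec_Pre} explains how approximate dual solutions bound $\thet_i$, and Sec.~\ref{Sec_Diag} develops the facts about graph matrices.
In Sec.~\ref{Sec_Dense} we treat fixed $p$ and prove Thm.~\ref{Thm_Strict}.
Thm.~\ref{Thm_Tail} is proved in Sec.~\ref{Sec_Conc}.
Sec.~\ref{Sec_Sparse} contains the proofs of Thms.~\ref{Thm_Sparse} and~\ref{Thm_Main}.

\subsubsection{Notation.}
We write $A$ for the adjacency matrix, $I$ for the identity, $J$ for the all-ones matrix, and $x_+=\max\{x,0\}$.
For a symmetric matrix $M$, $\lambda_1(M)$ is the largest eigenvalue, $\|M\|$ is the operator norm, and $M\succeq0$ means that $M$ is positive semidefinite.
Further, $\scal MX=\tr(MX)$.
We put $\xi=(b-p)/\sqrt{p(1-p)}$.
The matrix $\Xi$ has zero diagonal and entries $\xi_{uv}=(A_{uv}-p)/\sqrt{p(1-p)}$ for $u\neq v$.
By $U_k$ we denote the orthonormal polynomials of $S$, given by $U_0=1$, $U_1=x$, $U_{k+1}=xU_k-U_{k-1}$.
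By $\He_k$ we denote the monic Hermite polynomials, so that $\Erw\,\He_k(g)^2=k!$.

\section{Preliminaries}\label{Sec_Pre}

Define sets $K_i(0),K_i(1)\subset\RR$ by
$$K_{1/2}(0)=(-\infty,0],\quad K_1(0)=K_2(0)=\{0\},$$
$$K_{1/2}(1)=K_1(1)=\RR,\quad K_2(1)=[0,\infty).$$
Thus the function (\ref{eqphi}) is the point of $K_i(b)$ nearest to $g+t$.
A matrix $X\succeq0$ is \emph{$i$-feasible} for $G$ if $X_{uv}y\leq0$ for all $u\neq v$ and all $y\in K_i(A_{uv})$.
For $i=2$ this means $X_{uv}\leq0$ on edges, and for $i=1$ it means $X_{uv}=0$ on edges. For $i=1/2$ it means $X_{uv}=0$ on edges and $X_{uv}\geq0$ elsewhere.
We use the standard formulation (cf.\ \cite{Lovasz,Schrijver,Szegedy})
$$\thet_i(G)=\max\{\scal JX:\ X\text{ is $i$-feasible for $G$},\ \tr X=1\}.$$
Adding edges does not increase $\thet_i$. Moreover, for every $p>0$,
\begin{equation}\label{eqeig}
\thet_2(G)\leq\lambda_1(J-A/p),
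\end{equation}
because $\scal AX\leq0$ for $2$-feasible $X$.
Lov\'asz \cite{Lovasz} and Szegedy \cite{Szegedy} proved that every graph of order $n$ satisfies
\begin{equation}\label{eqprod}
\thet_i(G)\,\thet_{1/i}(\bar G)\geq n\qquad(i\in\{1/2,1,2\}).
\end{equation}
We also have
\begin{equation}\label{eqcu}
\thet_i(G)=\max\sum_{u\in V}c_u,\qquad c_u=2\scal{x_0}{x_u}-\|x_u\|^2,
\end{equation}
where $x_0$ is a unit vector and the Gram matrix of $(x_u)_{u\in V}$ is $i$-feasible.
Indeed, optimizing over $x_0$ and over a common scalar factor of the $x_u$ turns the sum into $\|\sum_ux_u\|^2/\sum_u\|x_u\|^2$.
Splitting the sum in (\ref{eqcu}) gives the following inequality from \cite{CO}:
\begin{equation}\label{eqsub}
\thet_i(G)\leq\thet_i(G[W])+\thet_i(G[V\setminus W])\qquad(W\subset V).
\end{equation}

Let $\Lambda(G)$ be the maximum of $\sum_{u\neq v}|X_{uv}|$ over all $2$-feasible $X$ of trace $1$.

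\begin{lemma}\label{Lemma_Cert}
Suppose that $Y\succeq0$, that $Y_{uu}\leq\lambda$ for all $u$, and that $Y_{uv}+1$ has distance at most $\eta$ from $K_i(A_{uv})$ for all $u\neq v$.
Then $\thet_i(G)\leq1+\lambda+\eta\Lambda(G)$.
\end{lemma}
\begin{proof}
An $i$-feasible $X$ of trace $1$ is $2$-feasible. Therefore,
$$0\leq\scal YX\leq\lambda-\sum_{u\neq v}X_{uv}+\eta\Lambda(G)=\lambda+1-\scal JX+\eta\Lambda(G).$$
\qed\end{proof}

\begin{lemma}\label{Lemma_L1}
If $np(1-p)\geq\ln n$, then $\Erw\Lambda(\gnp)\leq1+C\sqrt{n(1-p)/p}$ for an absolute constant $C$.
\end{lemma}
\begin{proof}
Let $X$ be $2$-feasible of trace $1$.
Then $\sum_{u\neq v}X_{uv}\geq-1$, and $(X_{uv})_+=0$ on edges. Hence
$$\sum_{u\neq v}|X_{uv}|\leq1+4\sum_{u<v}(X_{uv})_+=1+\frac4p\sum_{u<v}(p-A_{uv})(X_{uv})_+.$$
We take the supremum of the last sum over \emph{all} $X\succeq0$ of trace $1$.
Let $R$ be the symmetric matrix with zero diagonal and $R_{uv}=\pm|A_{uv}-p|$, with independent uniform signs for $u<v$.
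Symmetrization and the contraction principle for the $1$-Lipschitz map $x\mapsto x_+$ (cf.\ \cite[Chs.~4 and 6]{LT}) give
$$\Erw\sup_X\sum_{u<v}(p-A_{uv})(X_{uv})_+\leq2\,\Erw\sup_X\sum_{u<v}R_{uv}X_{uv}\leq\Erw\|R\|.$$
The entries of $R$ above the diagonal are independent and symmetric, are bounded by $1$, and have variance $p(1-p)$.
For such matrices $\Erw\|R\|=O(\sqrt{np(1-p)}+\sqrt{\ln n})$ by \cite{BvH}.
\qed\end{proof}

\section{Graph Matrices}\label{Sec_Diag}

\emph{Throughout this section we assume that $\min\{p,1-p\}=n^{-o(1)}$.} Then $|\xi_{uv}|\leq n^{o(1)}$.

\subsection{Blocks and Chains}

A \emph{diagram} $\alpha$ is a finite connected simple graph with an ordered pair of distinct vertices, its \emph{terminals}.
Isomorphisms have to respect the ordered terminals, and isomorphic diagrams are identified.
Let $|\alpha|$ be the number of vertices.
The matrix $M_\alpha$ has zero diagonal and
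$$M_\alpha(u,v)=n^{-(|\alpha|-2)/2}\sum_\iota\prod_{\{x,y\}\in E(\alpha)}\xi_{\iota(x)\iota(y)}\qquad(u\neq v),$$
where $\iota$ ranges over the injections of the vertex set of $\alpha$ into $V$ that map the terminals to $(u,v)$.
We extend $h\mapsto M_h$ linearly to finite formal combinations $h=\sum h_\alpha\alpha$.
We call $h$ \emph{symmetric} if it is invariant under exchanging the terminals; then $M_h$ is symmetric.
Let $\scal\alpha\beta$ be the number of isomorphisms from $\alpha$ to $\beta$.
This defines a scalar product and a norm $\|h\|$.
Products of the $\xi_{uv}$ over distinct edge sets are orthonormal. Hence, for diagrams of bounded order,
\begin{equation}\label{eqL2}
(1-O(1/n))\|h\|^2\leq\Erw M_h(u,v)^2\leq\|h\|^2\qquad(u\neq v).
\end{equation}

The \emph{series composition} $\alpha*\beta$ identifies the second terminal of $\alpha$ with the first terminal of $\beta$, and keeps the other two as terminals.
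The \emph{parallel composition} $\alpha\parallel\beta$ identifies the two first terminals and the two second terminals.
Both are extended bilinearly.
A \emph{block} is a diagram without a cut vertex; the single edge $e$ is a block.
A \emph{chain} is a series composition of at least two blocks.
Let $\cB$ and $\cC$ be the spaces of symmetric combinations of blocks and of chains, respectively.

The terminals of a chain are non-adjacent, and its remaining \emph{inner} vertices induce a connected graph.
A parallel composition of two or more chains, or of $e$ and any number of chains, is a block.
Thus, for polynomials
\begin{equation}\label{eqexpand}
q(x)=\sum_{k\geq2}q_kU_k(x),\qquad
\psi(g,b)=\sum_{a\in\{0,1\},\,k\geq0}\psi_{a,k}\,\xi^a\frac{\He_k(g)}{\sqrt{k!}}
\end{equation}
with $\psi_{0,0}=\psi_{0,1}=0$, and for $w\in\cB$, $z\in\cC$, we may define
$$q[w]=\sum_kq_kw^{*k}\in\cC,\qquad
\psi[z]=\sum_{a,k}\frac{\psi_{a,k}}{\sqrt{k!}}\;e^{\parallel a}\parallel z^{\parallel k}\in\cB.$$
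Here factors with exponent $0$ are omitted.
An isomorphism of chains maps the blocks to each other in order, and an isomorphism of parallel compositions permutes the chains. Consequently,
\begin{equation}\label{eqFock}
\scal{q[w]}{q[w']}=\sum_kq_k^2\scal w{w'}^k,\qquad
\scal{\psi[z]}{\psi[z']}=\sum_{a,k}\psi_{a,k}^2\scal z{z'}^k.
\end{equation}

The next two lemmas say that $q[w]$ corresponds to applying $q$ to the spectrum, and $\psi[z]$ to applying $\psi$ to the entries.

\begin{lemma}\label{Lemma_Series}
Fix $w\in\cB$ with $\|w\|=1$, and $q$ as in (\ref{eqexpand}).
Whp.\ all off-diagonal entries of $\sqrt n\,q(M_w/\sqrt n)-M_{q[w]}$ are $O(n^{-1/5})$, and all diagonal entries are $O(n^{3/10})$.
\end{lemma}

\begin{lemma}\label{Lemma_Parallel}
Fix $z\in\cC$ with $\|z\|=1$. Let $\psi$ be as in (\ref{eqexpand}), with degree and coefficients bounded independently of $n$.
Whp.\ we have $\psi(M_z(u,v),A_{uv})=M_{\psi[z]}(u,v)+O(n^{-1/5})$ for all $u\neq v$.
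\end{lemma}

\begin{lemma}\label{Lemma_Norm}
Fix $r\geq2$. Let $w=w(n)\in\cB$ involve only blocks of order at most $r$.
Then $\|M_w\|\leq2r^2\|w\|\sqrt n$ whp.
\end{lemma}

We shall use hypercontractivity \cite[Ch.~10]{ODonnell}: a polynomial $P$ of degree at most $k$ in the $A_{uv}$ satisfies $\|P\|_s\leq(s/\min\{p,1-p\})^{k/2}\|P\|_2$ for $s\geq2$.
With $s=100$ and Markov's inequality, we see that for $P$ of bounded degree
\begin{equation}\label{eqhyper}
\Erw P^2\leq n^{-1/2+o(1)}\quad\text{implies}\quad\pr(|P|>n^{-1/5})=O(n^{-4}).
\end{equation}

\noindent\emph{Proof of L.~\ref{Lemma_Parallel}.}
Let $Z=M_z(u,v)$ and $Z_k=M_{z^{\parallel k}}(u,v)$, with $Z_0=1$.
For fixed $l,k$, expand $\Erw[Z^lZ_k]$ as a sum over $l+k$ embedded chains from $u$ to $v$. The last $k$ of them have disjoint sets of inner vertices.
Each inner vertex of each chain carries a factor $n^{-1/2}$.
In a non-zero term every edge that is used is used at least twice, and hence so is every inner vertex.
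The terms in which some inner vertex is used at least three times contribute $O(n^{-1/2+o(1)})$.

In the other terms each inner vertex lies in exactly two chains, and it has the same neighbors in both.
Since the inner vertices of a chain induce a connected graph, these two chains have the same image.
Thus the chains are paired, and no pair lies among the last $k$.
Summing over the diagrams and embeddings, each pair contributes $\|z\|^2+O(1/n)$.
The number of such pairings is $l(l-1)\cdots(l-k+1)\,\Erw g^{l-k}$ if $l\geq k$, and $0$ otherwise. This equals $\Erw[g^l\He_k(g)]$, whence
$$\Erw[Z^lZ_k]=\Erw[g^l\He_k(g)]+O(n^{-1/2+o(1)}).$$
Also $\Erw Z_k^2=k!+O(1/n)$ by (\ref{eqL2}).
Expanding the square, we get $\Erw(\He_k(Z)-Z_k)^2\leq n^{-1/2+o(1)}$.
Finally, parallel composition with $e$ multiplies the $(u,v)$-entry by $\xi_{uv}$, which is independent of $Z$ and $Z_k$.
The lemma follows from (\ref{eqhyper}) and the union bound.
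\qed

\subsection{Spectral Considerations}

Let $w\in\cB$ have norm $1$ and involve only blocks of order at most $r$, and let $N=M_w/\sqrt n$.
For a subgraph $H$ of the complete graph on $V$, let $\xi^H$ be the product of the $\xi_{xy}$ over its edges.
Then
$$N(u,v)=\sum_H\omega(H,u,v)\,\xi^H,$$
where $\omega(H,u,v)=w_\beta\scal\beta\beta n^{-(|H|-1)/2}$ if $H$ with terminals $(u,v)$ is isomorphic to the block $\beta$, and $\omega(H,u,v)=0$ otherwise.
We have $\omega(H,u,v)=\omega(H,v,u)$. By (\ref{eqL2}),
\begin{equation}\label{eqomega}
(1-O(1/n))/n\leq\sum_H\omega(H,u,v)^2\leq1/n\qquad(u\neq v).
\end{equation}

The non-zero terms of $\Erw\tr N^\ell$ are indexed by \emph{tours} $u_0,H_1,u_1,\ldots,H_\ell,u_\ell=u_0$.
Here each $(H_k,u_{k-1},u_k)$ is a block, and every edge that is used belongs to at least two of the $H_k$.
Let $P_k$ be the set of vertices of $H_k$ that equal $u_0$ or lie in some $H_j$ with $j<k$. Define $F_k$ in the same way with $j>k$.
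Then $u_{k-1}\in P_k$, $u_k\in F_k$, and each edge of $H_k$ lies inside $P_k$ or inside $F_k$.
As $H_k$ is connected, $P_k\cup F_k=V(H_k)$ and $P_k\cap F_k\neq\emptyset$.
We call $D=\sum_k(|P_k\cap F_k|-1)\geq0$ the \emph{defect} of the tour.
Count the vertices other than $u_0$ once by their first and once by their last occurrence, and average. This shows that their number is
\begin{equation}\label{eqdefect}
\sum_k(|H_k|-|P_k|)=\sum_k\frac{|H_k|-1}2-\frac D2.
\end{equation}

Suppose that $|P_k\cap F_k|=1$.
No edge of $H_k$ joins $P_k\setminus F_k$ to $F_k\setminus P_k$, and $H_k$ has no cut vertex, so one of these two sets is empty.
Thus either $P_k=\{u_{k-1}\}$, and we call step $k$ \emph{opening}, or $F_k=\{u_k\}$, and we call it \emph{closing}.
An opening step uses each of its edges for the first time, and a closing step for the last time.
The remaining steps are \emph{irregular}. There are at most $D$ of them.

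\medskip\noindent\emph{Proof of L.~\ref{Lemma_Series}.}
We first describe the tours with $D=0$.
We claim that each closing step retraces the most recent opening step that has not been retraced yet: it uses the same graph, with the terminals exchanged.
We prove this together with the following invariant.
Before step $k$, the opening steps not yet retraced form a (possibly empty) series composition $Q$ from $u_0$ to $u_{k-1}$. Each edge of $Q$ has been used once, and no other edge used so far is ever used again.

Opening steps preserve the invariant.
If step $k$ is closing, then its edges were used before, so $H_k\subset Q$.
As $H_k$ has no cut vertex and contains $u_{k-1}$, it lies in the last block $H_j$ of $Q$.
The vertices of $H_k-u_k$ do not occur later, so all edges of $Q$ at these vertices belong to $H_k$.
Since $H_j-u_k$ is connected, it follows that $H_k=H_j$.
Moreover, $u_{j-1}$ either equals $u_0$ or meets an edge of $Q$ outside $H_j$, which has to be used later.
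Hence $u_{j-1}\in F_k=\{u_k\}$. This proves the claim and restores the invariant.

Thus a tour of defect $0$ determines a non-crossing pairing of its steps.
Conversely, given such a pairing, we obtain a tour of defect $0$ by letting the first step of each pair use only new vertices apart from its starting point, and letting the second step retrace it.
By (\ref{eqomega}) and the symmetry between the vertices, each pair contributes a factor $1+O(1/n)$ when we sum over its graph and its second terminal.
By (\ref{eqdefect}), for fixed $\ell$ the tours with $D\geq1$ contribute $O(n^{-1/2+o(1)})$ to $n^{-1}\Erw\tr N^\ell$.

Now let $N_k=M_{w^{*k}}/\sqrt n$ and $N_0=I$.
Then $\Erw\tr(N^lN_k)$ is the sum over those tours of length $l+k$ whose last $k$ graphs form an embedded series composition.
If $D=0$, this means that no pair lies among the last $k$ steps.
Such pairings correspond to non-negative paths from $0$ to $k$ with $l$ steps $\pm1$.
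By the recursion for the $U_k$, there are $\Erw[S^lU_k(S)]$ of these. Hence
$$n^{-1}\Erw\tr(N^lN_k)=\Erw[S^lU_k(S)]+O(n^{-1/2+o(1)}).$$
Also $n^{-1}\Erw\tr N_k^2=1+O(1/n)$ by (\ref{eqL2}).
Therefore $R=U_k(N)-N_k$ satisfies $n^{-1}\Erw\tr R^2\leq n^{-1/2+o(1)}$.
By symmetry, both $\Erw R_{uu}^2$ and $n\,\Erw R_{uv}^2$ ($u\neq v$) are at most $n^{-1/2+o(1)}$.
Now apply (\ref{eqhyper}) and the union bound.
\qed

\medskip\noindent\emph{Proof of L.~\ref{Lemma_Norm}.}
We may assume that $\|w\|=1$.
We encode tours of length $\ell=2\lceil\ln^2n\rceil$, in the spirit of \cite{FK}.
Call an edge \emph{spoilt} if an irregular step uses it. There are at most $r^2D$ spoilt edges.
Every other edge of the tour is used exactly twice, once by an opening and once by a closing step.
An opening and a closing step are \emph{twins} if they use the same graph and this graph has no spoilt edge.
Steps without a twin are \emph{exceptional}.

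We claim that at most $3r^4D$ steps are exceptional.
Each opening graph meets the union of the earlier opening graphs in at most one vertex.
Hence every block contained in the union of the opening graphs lies in a single one of them.
Reversing time, we see that the same holds for the closing graphs.
Thus an opening graph $H$ without spoilt edges lies in a closing graph $H'$.
If $H'$ has no spoilt edge either, then it lies in an opening graph, which must be $H$, and the two steps are twins.
Otherwise $H'$ is one of at most $r^2D$ closing graphs with a spoilt edge, each of which contains at most $r^2$ opening graphs.
So at most $r^2D+r^4D$ opening steps are exceptional, and likewise for closing steps.
As $1+2r^2+2r^4\leq3r^4$, the claim follows.

Let $\omega(H)=\max_{u,v}|\omega(H,u,v)|\leq r!\,n^{-(|H|-1)/2}$.
By (\ref{eqomega}), $\sum_H\omega(H)^2\leq n$. By symmetry,
\begin{equation}\label{eqthrough}
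\sum_{H\ni u}\omega(H)^2\leq r\qquad(u\in V).
\end{equation}
Let $n_k=|H_k|-|P_k|$ be the number of new vertices of step $k$.
By (\ref{eqdefect}), the numbers $n_k-(|H_k|-1)/2$ sum to $-D/2$, and those of two twins cancel.
Together with the claim this gives
$$\prod_{k\text{ exceptional}}n^{-(|H_k|-1)/2}\leq\prod_{k\text{ exceptional}}n^{-n_k-1/(6r^4)}.$$
Each edge of a pair of twins contributes $\Erw\xi^2=1$ to the expectation, and the other edges contribute at most $n^{o(1)}$ per exceptional step.
Therefore, the absolute value of the term of a tour is at most the product of the following charges:
$\omega(H_k)^2$ for an opening twin, $1$ for a closing twin, and $n^{-n_k-1/(6r^4)+o(1)}$ for an exceptional step.

We sum over the tours step by step, recording which of these three types each step has.
Suppose that the first $k-1$ steps and their types are given.
\begin{itemize}
\item For an opening twin, the total charge of all choices of $H_k$ and $u_k$ is at most $r^2$, by (\ref{eqthrough}).
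\item For a closing twin, $u_{k-1}$ lies in no later graph. Hence exactly one earlier opening twin contains $u_{k-1}$ and has not been repeated before step $k$, and its graph is $H_k$. There are at most $r$ choices of $u_k$.
\item An exceptional step with $n_k$ new vertices can be chosen in $O(n^{n_k}\ell^r)$ ways. So the total charge is $o(1)$, uniformly in the earlier steps.
\end{itemize}
Thus $\Erw\tr N^\ell\leq n(r^2+r+o(1))^\ell$.
Since $r^2+r\leq\frac34\cdot2r^2$, Markov's inequality gives $\pr(\|N\|>2r^2)=o(1)$.
\qed

\section{The Probable Value of $\thet_i(\gnp)$ for Fixed $p$}\label{Sec_Dense}

\emph{In this section $0<p<1$ and $i$ are fixed.}
In Sec.~\ref{Sec_Iter} we derive an upper bound on $\thet_i(\gnp)$ from a pair of functions.
In Sec.~\ref{Sec_Opt} we choose this pair, and in Sec.~\ref{Sec_Lower} we show that the resulting bound is tight.

\subsection{Bounding $\thet_i(\gnp)$ from Above}\label{Sec_Iter}

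Let $f(x)$, $\phi(x,0)$ and $\phi(x,1)$ be real functions, each of which is Lipschitz or a polynomial. Decompose
$$f(S)=f_0+f_1S+\sigma\tilde f(S),\qquad\phi(g,b)=\phi_0+\phi_1g+\nu\tilde\phi(g,b).$$
Here $\sigma,\nu\geq0$, the functions $\tilde f$ and $\tilde\phi$ have $L^2$-norm one, $\tilde f$ is orthogonal to $1$ and $S$, and $\tilde\phi$ is orthogonal to $1$ and $g$.
Let $\phi'$ be the derivative with respect to $g$. Let $\partial f=(f(S)-f(S'))/(S-S')$, where $S'$ is an independent copy of $S$.
Since $\He_k'=k\He_{k-1}$ and $\partial U_k=\sum_{j=0}^{k-1}U_j(S)U_{k-1-j}(S')$, we have $\Erw\phi'=\phi_1$ and $\Erw\,\partial f=f_1$. For polynomials we also get, in the notation of (\ref{eqexpand}),
\begin{equation}\label{eqSobolev}
\Var(\partial f)=\sigma^2\sum_kk\tilde f_k^2,\qquad\Var(\phi')=\nu^2\sum_{a,k}k\tilde\phi_{a,k}^2.
\end{equation}
We call $(f,\phi)$ \emph{admissible} if
\begin{enumerate}
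\item[A1.] $f(x)\geq0$ and $\phi(x,b)\in K_i(b)$ for all $x\in\RR$, $b\in\{0,1\}$, and $f_1,\phi_0,\phi_1>0$,
\item[A2.] $\sigma\nu=f_1\phi_1$,
\item[A3.] $\Var(\partial f)\Var(\phi')<\sigma^2\nu^2$.
\end{enumerate}
The \emph{value} of the pair is $f_0\phi_1/(\sigma\phi_0)$.
Multiplying $\phi$ by a positive number affects neither admissibility nor the value.
We may therefore \emph{normalize} the pair so that $\phi_1=\sigma$. Then $\nu=f_1$, and the value is $f_0/\phi_0$.

\begin{proposition}\label{Prop_Upper}
Let $(f,\phi)$ be an admissible pair of polynomials of value $\kappa$, and let $\eps>0$.
Then $\thet_i(\gnp)\leq(\kappa+\eps)\sqrt n$ whp.
\end{proposition}
\begin{proof}
Normalize the pair, and define
$$w_0=e,\qquad z_j=\tilde f[w_j]\in\cC,\qquad w_{j+1}=\tilde\phi[z_j]\in\cB.$$
Let $\Psi(x)=\sum_{a,k}\tilde\phi_{a,k}^2\big(\sum_l\tilde f_l^2x^l\big)^k$.
This polynomial has non-negative coefficients, and $\Psi(1)=1$. By (\ref{eqSobolev}) and A3, $\Psi'(1)<1$.
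By (\ref{eqFock}), all $w_j$ and $z_j$ have norm $1$, and $\scal{w_{j+2}}{w_{j+1}}=\Psi(\scal{w_{j+1}}{w_j})$.
As $1-\Psi(x)\leq\Psi'(1)(1-x)$ on $[-1,1]$, the differences $h_j=w_{j+1}-w_j$ satisfy $\|h_j\|\to0$.

To apply L.~\ref{Lemma_Norm} we must also control the size of the diagrams.
Let $h^{(k)}$ be the part of $h$ that consists of diagrams with $k$ edges, and let $\|h\|_s^2=\sum_ks^k\|h^{(k)}\|^2$ for $s\geq1$.
The number of edges is additive under both compositions. So the argument for (\ref{eqFock}) also gives $\|w_{j+1}\|_s^2\leq s\Psi(\|w_j\|_s^2)$, where the factor $s$ accounts for the edge $e$.
Since $\Psi'(1)<1$, there are $1<s\leq x$ with $s\Psi(x)\leq x$.
By induction, $\|w_j\|_s^2\leq x$ for all $j$.
Hence $\|h_j^{(k)}\|\leq\min\{\|h_j\|,2\sqrt x\,s^{-k/2}\}$. By dominated convergence,
$$\sum_k2(k+1)^2\|h_j^{(k)}\|\to0\qquad(j\to\infty).$$
A diagram with $k$ edges has order at most $k+1$, and each $h_j$ has only finitely many parts.
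Thus, given $\gamma>0$, L.~\ref{Lemma_Norm} provides a fixed $j$ such that $f_1\|M_{h_j}\|\leq\gamma\sqrt n$ whp. In this case
$$Y=\phi_0^{-1}\Big(\sqrt n\,f(M_{w_j}/\sqrt n)+f_1M_{h_j}+\gamma\sqrt n\,I\Big)\succeq0,$$
because $f\geq0$ on $\RR$.
By L.~\ref{Lemma_Series}, whp.\ all diagonal entries of $Y$ are $(f_0+\gamma+o(1))\sqrt n/\phi_0$.
By L.~\ref{Lemma_Series} and L.~\ref{Lemma_Parallel}, whp.\ for all $u\neq v$
\begin{align*}
\phi_0(Y_{uv}+1)&=\phi_0+\sigma M_{z_j}(u,v)+f_1M_{w_{j+1}}(u,v)+O(n^{-1/5})\\
&=\phi\big(M_{z_j}(u,v),A_{uv}\big)+O(n^{-1/5}),
\end{align*}
where we used $\sigma=\phi_1$ and $f_1=\nu$.
By A1, $Y_{uv}+1$ has distance $O(n^{-1/5})$ from $K_i(A_{uv})$.
By L.~\ref{Lemma_L1} and Markov's inequality, $n^{-1/5}\Lambda(\gnp)=o(\sqrt n)$ whp.
So L.~\ref{Lemma_Cert} proves the assertion, provided that $\gamma<\eps\phi_0$.
\qed\end{proof}

\subsection{The Choice of $f$ and $\phi$}\label{Sec_Opt}

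\begin{lemma}\label{Lemma_Pair}
Condition (\ref{eqt}) has a solution.
For any solution $t$, the function $f(x)=(x+\tau(\rho))_+$ and the function $\phi$ from (\ref{eqphi}) form an admissible pair, whose value is the right hand side of (\ref{eqkappa}).
The same $t$ solves (\ref{eqt}) for $(1/i,1-p)$ in place of $(i,p)$, with the reciprocal value.
\end{lemma}
\begin{proof}
For any $0<\rho<1$, let $\delta=\rho(1-\rho)$, $\tau=\tau(\rho)$ and $f(x)=(x+\tau)_+$.
The function $f(S)-(S+\tau)=(-S-\tau)_+$ has mean $m(\rho)$, linear coefficient $-\rho$, and the same non-linear part as $f$.
Hence $f_1=1-\rho$, so that $\tau(1-\rho)=-\tau$ and $f_0=m(1-\rho)$.
The product of the two functions vanishes. Taking its expectation, we get
\begin{equation}\label{eqsigma}
\sigma^2=\delta-m(\rho)m(1-\rho).
\end{equation}
This is positive, as $f$ is not affine on $[-2,2]$.
Therefore $1/(m(\rho)m(1-\rho))-1/\delta$ is a positive continuous function of $\rho\in(0,1)$.

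Observe that $g+t-\phi(g,b)$ is the function (\ref{eqphi}) for the index $1/i$, evaluated at $(g,1-b)$.
So passing from $(i,p)$ to $(1/i,1-p)$ replaces $(\rho,\mu,\bar\mu)$ by $(1-\rho,\bar\mu,\mu)$.
This preserves (\ref{eqt}) and inverts (\ref{eqkappa}).
In particular, it suffices to solve (\ref{eqt}) for $i\in\{1,2\}$.
For these $i$ and $t\geq0$ we have $\rho=\Erw\phi'\in[p/2,p]$.
Moreover, $\mu$ and $\bar\mu$ have derivatives $\rho$ and $1-\rho$ with respect to $t$, and $\mu\geq0\geq\bar\mu$ at $t=0$.
Thus, to the right of the zero of $\bar\mu$, the function $1/(\mu\bar\mu)$ decreases from $\infty$ to $0$.
The intermediate value theorem yields a solution.

Now let $t$ be a solution.
We have $\phi_0=\mu$ and $\phi_1=\rho$, and A1 is clear.
Taking the expectation of $\phi\cdot(g+t-\phi)=0$ gives $\nu^2=\delta+\mu\bar\mu$.
By (\ref{eqt}) and (\ref{eqsigma}),
$$\sigma^2=\frac{\delta^2}{\delta+\mu\bar\mu}=\frac{\delta\,m(\rho)m(1-\rho)}{\mu\bar\mu}.$$
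The first expression shows that $\sigma\nu=\delta=f_1\phi_1$, which is A2.
The second shows that the value $m(1-\rho)\rho/(\sigma\mu)$ equals (\ref{eqkappa}).
Finally, $\phi'\in\{0,1\}$ has mean $\rho$, so $\Var(\phi')=\delta$.
The variable $\partial f\in[0,1]$ has mean $1-\rho$ and lies in $(0,1)$ with positive probability, so $\Var(\partial f)<\delta$.
This proves A3.
\qed\end{proof}

\begin{lemma}\label{Lemma_Poly}
The value of the pair in L.~\ref{Lemma_Pair} is a limit of values of admissible pairs of polynomials.
\end{lemma}
\begin{proof}
In the Gaussian Sobolev space $W^{1,2}$, each of $(g+t)_+$ and $(-g-t)_+$ is a limit of squares of smooth compactly supported functions.
Polynomials are dense in the Gaussian space $W^{1,4}$ \cite[Ch.~5]{Bogachev}, and squaring is continuous from $W^{1,4}$ to $W^{1,2}$.
So we can replace the positive parts in (\ref{eqphi}) by squares of polynomials.
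This keeps $\phi(x,b)\in K_i(b)$, and it changes $\phi_0$, $\phi_1$, $\nu$ and $\Var(\phi')$ arbitrarily little.

Next, consider a Lipschitz function that is non-negative on $[-2,2]$.
We smooth it, add a small positive constant, approximate the square root of the result in $C^1[-2,2]$ by a polynomial, and square.
We obtain polynomials that are non-negative on $\RR$ and that converge to the given function uniformly on $[-2,2]$, with bounded Lipschitz constants.
Then $f_0$, $f_1$ and $\sigma$ converge, and so does $\Var(\partial f)$ by dominated convergence.

It remains to restore A2.
For a small $\gamma>0$ let $f^\pm(x)=f(x)+\gamma(2\pm x)$.
These functions are non-negative on $[-2,2]$. They have the same $\sigma$ as $f$, and their linear coefficients are $f_1\pm\gamma$.
Hence $\sigma\nu-f_1\phi_1$ is negative for $(f^+,\phi)$ and positive for $(f^-,\phi)$.
These signs persist if we replace $f^+$, $f^-$ and $\phi$ by sufficiently good polynomial approximations as above.
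Then some convex combination of the two approximations of $f^\pm$ satisfies A2.
Its parameters differ from those of $f$ by $O(\gamma)$.
Thus for small $\gamma$ the strict inequalities in A1 and A3 hold as well, and the value converges as $\gamma\to0$.
\qed\end{proof}

\subsection{The Lower Bound}\label{Sec_Lower}

\begin{proposition}\label{Prop_Fixed}
The number $\kappa_i(p)$ does not depend on the solution of (\ref{eqt}), and it is continuous in $p$.
For fixed $p$ we have $\thet_i(\gnp)/\sqrt n\to\kappa_i(p)$ in probability.
\end{proposition}
\begin{proof}
Let $\kappa$ be the number obtained from some solution, and let $\eps>0$.
We apply L.~\ref{Lemma_Pair}, L.~\ref{Lemma_Poly} and Prop.~\ref{Prop_Upper} to $G=\gnp$ and to its complement. Whp.
$$\thet_i(G)\leq(\kappa+\eps)\sqrt n\quad\text{and}\quad\thet_{1/i}(\bar G)\leq(\kappa^{-1}+\eps)\sqrt n.$$
By (\ref{eqprod}), $\thet_i(G)/\sqrt n\to\kappa$ in probability. In particular, all solutions give the same $\kappa$.

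It suffices to prove continuity for $i\in\{1,2\}$.
If $p$ stays in a compact subset of $(0,1)$, then so does $\rho\in[p/2,p]$.
By (\ref{eqt}), $\mu\bar\mu$ is then bounded away from $0$ and $\infty$.
Hence the solutions $t$ stay bounded, and as $p\to p_0$ each of their limit points is a solution for $p_0$.
Continuity follows from (\ref{eqkappa}).
\qed\end{proof}

\noindent\emph{Proof of Thm.~\ref{Thm_Strict}.}
The identity $\kappa_i(p)\kappa_{1/i}(1-p)=1$ is contained in L.~\ref{Lemma_Pair}.
Let $(f,\phi)$ and $(\hat f,\hat\phi)$ be the normalized pairs of that lemma for $(2,p)$ and for $(1,1-p)$.
Then $\phi(g,b)\hat\phi(g,1-b)=0$.
We apply the Cauchy--Schwarz inequality to the non-linear parts and obtain
\begin{align*}
0\leq\Erw[f(S)\hat f(-S)]&\leq f_0\hat f_0-f_1\hat f_1+\sigma\hat\sigma,\\
0=\Erw[\phi(g,b)\hat\phi(g,1-b)]&>\phi_0\hat\phi_0+\sigma\hat\sigma-f_1\hat f_1.
\end{align*}
The last inequality is strict, because the non-linear part of $\hat\phi$ is non-zero and affine in $g$ for each $b$, whereas that of $\phi$ is not affine in $g$ for $b=1$.
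Thus $f_0\hat f_0>\phi_0\hat\phi_0$, i.e.\ $\kappa_2(p)>1/\kappa_1(1-p)=\kappa_1(p)$.
Consequently, $\kappa_{1/2}(p)=1/\kappa_2(1-p)<1/\kappa_1(1-p)=\kappa_1(p)$.
\qed

\section{The Concentration Result}\label{Sec_Conc}

We prove Thm.~\ref{Thm_Tail}. Let $G=\gnp$ and $\kappa=\kappa_i(p)$.
The first $\lceil(\kappa+2\eps)\sqrt n\rceil$ vertices are independent with probability $\exp(-O(n))$. As $\thet_i\geq\alpha$, this gives the lower bound on the probability.

For the upper bound we control the vertices of large weight by the subgraph they induce, an idea that goes back to \cite{AB}.
A symmetric $k\times k$ matrix with independent, centered, bounded entries on and above the diagonal has norm $O(\sqrt k+s)$ with probability at least $1-4\exp(-s^2)$ \cite[Sec.~4.4]{Vershynin}.
We apply this to $\Xi$ and to its principal submatrices, and use (\ref{eqeig}) and the union bound.
Since $n^{-1}\ln\binom n{\lfloor\gamma n\rfloor}$ is small for small $\gamma$, there are constants $C,\gamma>0$ such that with probability $1-\exp(-\Omega(n))$
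\begin{equation}\label{eqhered}
\thet_i(G)\leq C\sqrt n,\quad\text{and}\quad\thet_i(G[W])\leq\eps\sqrt n/5\ \text{ whenever }|W|\leq\gamma n.
\end{equation}
Put $L=C/\gamma$. Let $T(G)$ be the supremum of $\sum_u\min\{c_u,L/\sqrt n\}$ over the vector families in (\ref{eqcu}).
Replacing $x_u$ by $0$ makes $c_u=0$ and satisfies all constraints at $u$.
Hence changing the edges at one vertex changes $T$ by at most $L/\sqrt n$.
Azuma's inequality for the vertex exposure martingale gives
\begin{equation}\label{eqAzuma}
\pr(|T-\Erw T|>\eps\sqrt n/5)\leq\exp(-\Omega(n)).
\end{equation}
In an optimal solution of (\ref{eqcu}) all $c_u$ are non-negative.
So if (\ref{eqhered}) holds, then $W=\{u:c_u>L/\sqrt n\}$ has at most $\gamma n$ elements, and
$$T(G)\leq\thet_i(G)\leq T(G)+\thet_i(G[W])\leq T(G)+\eps\sqrt n/5.$$
By (\ref{eqAzuma}), $|\thet_i(G)-\Erw T|\leq2\eps\sqrt n/5$ with probability $1-\exp(-\Omega(n))$.
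Comparing with Prop.~\ref{Prop_Fixed}, we get $|\Erw T-\kappa\sqrt n|\leq3\eps\sqrt n/5$ for large $n$. This completes the proof.
\qed

\section{Sparse Random Graphs}\label{Sec_Sparse}

\emph{In Secs.~\ref{Sec_SparseI} and \ref{Sec_SparseII} we let $G=\gnp$, where $p\to0$ and $d=np\to\infty$, and we fix a small $\eps>0$.}
We shall prove that whp.
\begin{equation}\label{eqsparse}
\thet_2(G)\leq(2+O(\eps))\sqrt{n/p}\quad\text{and}\quad\bthet_2(G)\leq(1/2+O(\eps))\sqrt d.
\end{equation}
By (\ref{eqprod}), $\thet_{1/2}(G)\geq n/\bthet_2(G)$ and $\bthet_{1/2}(G)\geq n/\thet_2(G)$. So (\ref{eqsparse}) implies Thm.~\ref{Thm_Sparse}.
Let $W_0$ be the set of vertices of degree greater than $(1+\eps)d$.
By the Chernoff bound and Markov's inequality, $|W_0|\leq n/d^4$ whp.

\subsection{Bounding $\thet_2(\gnp)$ from Above}\label{Sec_SparseI}

Let $Q=-\Xi/\sqrt n$. Its off-diagonal entries have variance $1/n$ and absolute value at most $d^{-1/2}$.
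We use two results of Benaych-Georges, Bordenave and Knowles \cite[Thm.~2.5 and L.~4.1]{BBK}.
First, as $d\to\infty$, the non-backtracking matrix of $Q$ has spectral radius less than $1+\eps$ whp.
Secondly, a real number $\lambda>\max|Q_{uv}|$ is an eigenvalue of that matrix if and only if the symmetric matrix $L(\lambda)$ with
$$L(\lambda)_{uu}=\lambda+\sum_v\frac{\lambda Q_{uv}^2}{\lambda^2-Q_{uv}^2},\qquad
L(\lambda)_{uv}=-\frac{\lambda^2Q_{uv}}{\lambda^2-Q_{uv}^2}\quad(u\neq v)$$
is singular.
Since $L(\lambda)$ is positive definite for large $\lambda$, it follows by continuity, as in \cite{BBK}, that $L(1+\eps)\succeq0$ whp.

We restrict this matrix to $V'=V\setminus W_0$.
For $u\in V'$ we have $\sum_vQ_{uv}^2\leq1+\eps+o(1)$.
Hence $L(1+\eps)_{uu}\leq2+\eps+o(1)$, and $\sum_{v\neq u}|L(1+\eps)_{uv}+Q_{uv}|=O(d^{-1/2})$.
So the restriction of $Q$ to $V'$ has largest eigenvalue at most $2+\eps+o(1)$.
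As $J-A/p=I+\sqrt{n(1-p)/p}\,Q$, inequalities (\ref{eqeig}) and (\ref{eqsub}) give
$$\thet_2(G)\leq1+(2+\eps+o(1))\sqrt{n/p}+|W_0|.$$
Since $|W_0|\leq n/d^4=o(\sqrt{n/p})$ whp., this is the first bound in (\ref{eqsparse}).

\subsection{Bounding $\bthet_2(\gnp)$ from Above}\label{Sec_SparseII}

We apply L.~\ref{Lemma_Cert} with $i=2$ to the complement.
Thus $Y_{uv}+1$ should be close to $0$ on the edges of $G$, and close to $[0,\infty)$ on the other pairs.
If $d\geq2\ln n$, then $\Erw\Lambda(\bar G)=O(\sqrt d)$ by L.~\ref{Lemma_L1}, so that an error $\eta=o(1)$ costs only $o(\sqrt d)$ whp.
Passing to a subsequence, we may assume that $\ln d/\ln n$ converges. There are three cases.

\subsubsection{The case $d=n^{o(1)}$.}
We use vectors supported on tree-like neighborhoods, as in \cite{BKM,BT}.
Fix an integer $\ell\geq1/\eps$.
Let $W$ consist of $W_0$ and all vertices on cycles of length at most $4\ell$.
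The expected number of the latter is $n^{o(1)}$, so $|W|\leq n/d^3$ whp.
The probability that some $k\leq n/d^3$ vertices span at least $2k$ edges is at most
$$\sum_{k\leq n/d^3}\Big(\frac{\mathrm en}k\Big)^k\Big(\frac{\mathrm ekp}4\Big)^{2k}\leq\sum_{k\geq1}(2/d)^k=o(1).$$
Hence whp.\ every subgraph of $G[W]$ has a vertex of degree at most $3$, and $\bthet_2(G[W])\leq\chi(G[W])\leq4$.

Let $\Delta=\lceil(1+\eps)d\rceil$. We attach infinite trees to $G-W$ so as to obtain a $\Delta$-regular graph of girth greater than $4\ell$.
For $u\in V\setminus W$ define a vector $x_u$, indexed by the vertices $y$ of this graph, by $x_u(y)=(-\Delta^{-1/2})^{\mathrm{dist}(u,y)}$ if $\mathrm{dist}(u,y)\leq\ell$, and $x_u(y)=0$ otherwise.
Let $j=\mathrm{dist}(u,v)$.
If $y$ has distances $k,l\leq\ell$ from $u,v$, then the shortest paths between $u$, $v$ and $y$ form a tree.
So the number of such $y$ is the same as in the $\Delta$-regular tree, and it is $O(\Delta^{(k+l-j)/2})$.
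Therefore $\scal{x_u}{x_v}$ is a number $\gamma_j$ that depends on $j$ only, and
$$\gamma_0=\ell+1+o(1),\qquad\gamma_1=-(2\ell+o(1))\Delta^{-1/2},\qquad\gamma_j=O(1/\Delta)\quad(j\geq2).$$
The matrix $Y=(\scal{x_u}{x_v}/|\gamma_1|)_{u,v}$ satisfies the assumptions of L.~\ref{Lemma_Cert} for the complement of $G-W$, with $\eta=0$.
By (\ref{eqsub}), whp.\ $\bthet_2(G)\leq5+\gamma_0/|\gamma_1|\leq(1/2+O(\eps))\sqrt d$.

\subsubsection{The case $n^c\leq d\leq n^{1-c}$ for some $c>0$.}
Let $s(\zeta)=\Erw(S-\zeta)^{-1}$ for $\mathrm{Im}\,\zeta>0$.
Then $\mathrm{Im}\,s>0$, $1/s=-\zeta-s$, and $s\to1$ as $\zeta\to-2$.
Fix $\zeta$ such that $\mathrm{Re}\,s\geq1-\eps$.
Let $N=\Xi/\sqrt n$ and $R=(N-\zeta I)^{-1}$. We claim that whp., uniformly in $u\neq v$,
\begin{equation}\label{eqres}
R_{uu}=s+o(1),\qquad\sqrt d\,R_{uv}=-s^2A_{uv}+o(1).
\end{equation}
All resolvents below have norm at most $1/\mathrm{Im}\,\zeta$, and $k$ is a large fixed integer.

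Let $R'$ be the resolvent of $N$ with row and column $u$ removed, and let $x$ be the rest of column $u$.
Then $1/R_{uu}=-\zeta-x^TR'x$.
By the moment inequality for quadratic forms \cite[L.~B.26]{BS},
$$\Erw|x^TR'x-n^{-1}\tr R'|^k=O\big((\Erw\xi^4/n)^{k/2}+n^{1-k}\,\Erw\xi^{2k}\big)=O(d^{-k/2}).$$
Moreover, $|\tr R-\tr R'|=O(1)$. Since $d\to\infty$, the semicircle law \cite[Thm.~2.9]{BS} gives $n^{-1}\tr R\to s$ in probability.
The first part of (\ref{eqres}) follows by the union bound.

Now remove both $u$ and $v$. Let $R'$ be the resulting resolvent, and let $x,y$ be the rest of the columns $u,v$.
The Schur complement formula gives
\begin{equation}\label{eqSchur}
R_{uv}=-(N_{uv}-x^TR'y)(R_{uu}R_{vv}-R_{uv}^2).
\end{equation}
For a deterministic vector $a$, Rosenthal's inequality reads
$$\Erw|x^Ta|^k=O\big(n^{-k/2}\|a\|_2^k+n^{-1}d^{1-k/2}\|a\|_k^k\big).$$
Applied to $y$ and the rows of $R'$, it shows that $\Erw\|R'y\|_k^k=O(d^{1-k/2})$.
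Also $\Erw\|R'y\|_2^k=O(\Erw\|y\|_2^k)=O(1)$.
Applying the inequality once more, conditionally on $a=R'y$, we get
$$\Erw|\sqrt d\,x^TR'y|^k=O(p^{k/2}+d^{2-k/2}).$$
Hence whp.\ $x^TR'y=o(d^{-1/2})$ for all pairs.
As $\sqrt d\,N_{uv}=A_{uv}+o(1)$, Eq.~(\ref{eqSchur}) first shows that $R_{uv}=O(d^{-1/2})$, and then yields (\ref{eqres}).

The matrix $Y=\sqrt d\,\mathrm{Im}(R)/\mathrm{Im}(s^2)$ is positive semidefinite.
By (\ref{eqres}), $Y_{uv}+1=1-A_{uv}+o(1)$ and $Y_{uu}=(1+o(1))\sqrt d/(2\,\mathrm{Re}\,s)$.
So L.~\ref{Lemma_Cert} gives the desired bound.

\subsubsection{The case $p=n^{-o(1)}$.}
Here the results of Sec.~\ref{Sec_Diag} apply.
Let $f$ be a positive multiple of a large even power of $2+x$, chosen so that $f_0=1$ and $f_1\geq2-\eps$.
Let $w=-e$ and $z=\tilde f[w]$.
Put $a=f_1\sqrt{(1-p)/p}$ and $B=(1-b)/(1-p)=1-\sqrt{p/(1-p)}\,\xi$. The function
$$\phi(g,b)=aB\Big(1+\frac{\sigma g}{2a}\Big)^2$$
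vanishes for $b=1$ and is non-negative for $b=0$.
It can be written as $\phi=\phi_0-f_1\xi+\sigma g+\psi$, where
$$\phi_0=a+\frac{\sigma^2}{4a},\qquad\psi=\sigma(B-1)g+\frac{\sigma^2}{4a}(Bg^2-1).$$
The polynomial $\psi$ has the form (\ref{eqexpand}), with coefficients $O(\sqrt p)$.
By (\ref{eqFock}) and L.~\ref{Lemma_Norm}, $\|M_{\psi[z]}\|=o(\sqrt n)$ whp. In this case
$$Y=\phi_0^{-1}\big(\sqrt n\,f(M_w/\sqrt n)+M_{\psi[z]}+\eps\sqrt n\,I\big)\succeq0.$$
By L.~\ref{Lemma_Series} and L.~\ref{Lemma_Parallel}, whp.\ $Y_{uv}+1=\phi(M_z(u,v),A_{uv})/\phi_0+O(n^{-1/5})$ for all $u\neq v$, and
$$Y_{uu}\leq(1+\eps+o(1))\sqrt n/a\leq(1/2+O(\eps))\sqrt d.$$
Thus L.~\ref{Lemma_Cert} completes the proof of (\ref{eqsparse}), and hence of Thm.~\ref{Thm_Sparse}.
\qed

\subsection{Proof of Theorem \ref{Thm_Main}}

The first assertion is contained in L.~\ref{Lemma_Pair} and Prop.~\ref{Prop_Fixed}. Next, we claim that
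\begin{equation}\label{eqends}
\kappa_i(p)\sim2/\sqrt p\quad\text{and}\quad\kappa_i(1-p)\sim\sqrt p/2\qquad(p\to0).
\end{equation}
Let $p_j\to0$.
By Prop.~\ref{Prop_Fixed} there is an increasing sequence $n_j\geq j/p_j$ such that $\thet_i(G_{n_j,p_j})$ is within a factor $1\pm1/j$ of $\kappa_i(p_j)\sqrt{n_j}$ with probability at least $1/2$.
Comparing with Thm.~\ref{Thm_Sparse} gives the first relation. The second follows from Thm.~\ref{Thm_Strict}.

Suppose that $np(1-p)\to\infty$.
We show that $\thet_i(\gnp)/(\kappa_i(p)\sqrt n)\to1$ in probability.
Passing to a subsequence, we may assume that $p\to p_0$.
If $p_0\in\{0,1\}$, we use Thm.~\ref{Thm_Sparse} and (\ref{eqends}).
Otherwise we couple $\gnp$ between $G_{n,p_0-\gamma}$ and $G_{n,p_0+\gamma}$ for a small $\gamma>0$, and use the monotonicity of $\thet_i$ and Prop.~\ref{Prop_Fixed}.

As this holds for every such sequence, there is $c_0$ with the following property. For all $n$ and $p$ with $c_0/n\leq p\leq1-c_0/n$, the estimate of Thm.~\ref{Thm_Main} with $\eps/2$ in place of $\eps$ holds with probability at least $1/2$.
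Passing to subsequences and complements, we are left with $\thet_i(\gnp)$ and $\bthet_i(\gnp)$ for $c_0\leq np=O(1)$.
In this range $\kappa_i(p)\sqrt n$ has order $n$. By (\ref{eqcu}), changing the edges at one vertex changes $\thet_i$ by at most $1$, because $c_u\leq1$. So Azuma's inequality proves the assertion for $\thet_i(\gnp)$.
Further, by \cite[Thm.~2]{CO}, if $c_0$ is large and $c_0/n\leq p\leq n^{-3/4}$, then whp.\ $\bthet_i(\gnp)$ lies in an interval of length $5$ that depends only on $n$ and $p$.
By (\ref{eqends}), $5<\frac\eps2\kappa_i(1-p)\sqrt n$ for large $c_0$. This proves the assertion for $\bthet_i(\gnp)$.
\qed

\section{Conclusion}

We have found the leading terms of $\thet_{1/2}$, $\thet$ and $\thet_2$ on $\gnp$ whenever $np(1-p)\to\infty$.
In particular, the product inequalities (\ref{eqprod}) are asymptotically tight throughout this range.
The construction in Prop.~\ref{Prop_Upper} uses little about the sets $K_i(b)$, so it may be useful for other semidefinite programs with independent entrywise constraints.

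Two questions are left open.
Our proof gives no rate of convergence, and it would be interesting to know the second order term for fixed $p$.
Moreover, for a fixed average degree $d$, Thm.~\ref{Thm_Main} determines $\thet_i(G_{n,d/n})$ only up to a factor that tends to $1$ as $d\to\infty$.

\end{document}
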